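# Integer programming with upper bounds in time $2^{O(m\log^2 m)}\Delta^{O(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for integer programs with $m$ equations and arbitrary bounds on the variables. It runs in time $2^{O(m\log^2m)}\Delta^{O(1)}$ times a polynomial in the input length, where $\Delta$ is the largest $m\times m$ minor. For matrices with bounded entries, this lowers the exponent from $\tilde O(m^2)$ to $\tilde O(m)$ and refutes the ILP Hypothesis of Rohwedder and Węgrzycki.

## 1. Introduction

Consider the problem

$$\min\{c\cdot x:\ Ax=b,\ \ell\le x\le u,\ x\in\mathbb Z^n\},\tag{1}$$

where all data are integers and $A$ has full row rank $m\ge2$. Let $N$ be the largest absolute value of an entry of $A$, and $\Delta$ that of an $m\times m$ minor. Hadamard's inequality gives $\Delta\le m^{m/2}N^m$. In this section, running times omit a polynomial in the input length.

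### Previous results

Without upper bounds, the problem can be solved in time $(mN)^{O(m)}$ (Eisenbrand and Weismantel [5]; Jansen and Rohwedder [8]) and in time $2^{O(m)}\Delta^2$ (Gribanov et al. [7]). With upper bounds, the following are known.

- Eisenbrand and Weismantel [5] obtain $(mN)^{O(m^2)}$.
- Rohwedder and Węgrzycki [10] obtain $n^{m+1}O(mN)^m$. Even a 0/1 matrix can have $2^m$ distinct columns, so this exponent is also quadratic in the worst case.
- For *fixed* $m$, Chen, Mao and Zhang recently obtained $O_{m,\varepsilon}(N^{m+\varepsilon})$ for feasibility [1] and $O_{m,\varepsilon}(N^{2m+\varepsilon})$ for optimization [2]. They then lowered the latter exponent to $1.99986m$, or $1.9602m$ with randomization [3]. The dependence on $m$ is unspecified, so these theorems give no improvement when $N$ is bounded and $m$ grows.

For bounded $N$, the best known time is therefore $2^{\tilde O(m^2)}$. Rohwedder and Węgrzycki [10] formulated this barrier as two hypotheses about the feasibility version of (1).

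> **ILP Hypothesis.** For no $\varepsilon>0$ is there a $2^{O(m^{2-\varepsilon})}$-time algorithm for $N=O(1)$.
>
> **Strong ILP Hypothesis.** For no $\varepsilon>0$ and $\alpha\ge0$ is there a $2^{O(m^{2+\alpha-\varepsilon})}$-time algorithm for $N=2^{m^\alpha}$.

They proved that the first is equivalent to the same barrier for binary Closest String, Discrepancy Minimization, Set Multi-Cover and Set Multi-Packing.

### New results

**Theorem 1.** *Problem (1) can be solved deterministically in time $2^{O(m\log^2m)}\Delta^{O(1)}$ times a polynomial in the input length. All implied constants are absolute. In particular, the parameter dependence is at most $2^{O(m\log^2m)}N^{O(m)}$.*

**Corollary 2.** *The ILP Hypothesis is false, and the Strong ILP Hypothesis fails for every $\alpha\ge0$. The following can be solved in time $2^{O(m\log^2m)}$ times a polynomial:*

- *Closest String with $m$ binary strings;*
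- *Discrepancy Minimization with $m$ sets;*
- *weighted Set Multi-Cover and Set Multi-Packing on $m$ elements.*

Indeed, for $N=2^{m^\alpha}$ the exponent in Theorem 1 is $O(m^{1+\alpha}+m\log^2m)$. The standard formulation of each listed problem, with bounded slack variables, has $O(m)$ equations and $N\le2$.

Theorem 1 gives $(mN)^{O(m)}$ when $N\ge m^{\log m}$. For bounded $N$, it misses that bound by a factor $\log m$ in the exponent. For fixed $m$, the exponents of $N$ in [1–3] are smaller than ours. We have not optimized constants.

### Method and credit

We start from the key idea of Gribanov et al. [7]. They use the Löwner ellipsoid to move all columns into the Euclidean unit ball, after which a single determinant controls the size of the dynamic program.

We precondition repeatedly. At each stage, either a fractional solution can be rounded exactly, or all solutions nearly agree along some character of the column lattice. In the second case, we set aside the columns on which the character is large. We then pass to a sublattice or append the character as a new coordinate. The remaining columns stay in the unit ball, while the determinant grows or the rank falls. The determinant cannot exceed 1, so the process ends.

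This outline follows Chen, Mao and Zhang [1, 2] and, further back, Lenstra [9]. Rounding with a reserve, reduced costs, removal of heavy items and thin extra coordinates all appear in [1, 2]. Those papers use an inverse theorem for subset sums and coverings by Macbeath regions, both with dimension-dependent losses. We replace them by two new ingredients:

1. a flatness theorem whose losses are polynomial in $m+\log(n\Delta)$ (Sections 3 and 4);
2. an amortization, using a second ellipsoid, that pays for guessing the contribution of the removed columns (Lemma 9).

## 2. Preliminaries

Logarithms are to base 2. We write $\|\cdot\|$ for the Euclidean norm and $\|s\|_{\mathbb T}$ for the distance from $s\in\mathbb R$ to $\mathbb Z$.

**Preconditioning** [7, Section 3]. In polynomial time one can compute an invertible rational matrix $B$ such that $\|B^{-1}a\|\le1$ for every column $a$ of $A$, and $|\det B|\le2^{O(m)}\Delta$.

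Fix such a $B$ and put $D=\lceil|\det B|\rceil$. Hadamard's inequality applied to $B^{-1}A$ gives $\Delta\le D$.

**Reduction to binary variables.** We use the proximity argument of Cook et al. [4]. Compute an optimum $x^\circ$ of the linear relaxation. If (1) is feasible, let $z$ be an integer optimum closest to $x^\circ$ in $\ell_1$.

Write $z-x^\circ=\sum_j\alpha_jg_j$ with at most $n$ terms. Here $\alpha_j>0$, and the $g_j$ are nonzero integer vectors of minimal support in $\ker A$, sign-compatible with $z-x^\circ$. By Cramer's rule we may take $\|g_j\|_\infty\le\Delta$. If some $\alpha_j\ge1$, then $x^\circ+g_j$ and $z-g_j$ both satisfy the linear constraints. Hence $c\cdot g_j\ge0$, and $z-g_j$ is a closer integer optimum. This contradiction shows that $\|z-x^\circ\|_\infty\le nD$.

Restrict each variable to this range, shift it, and write it as a sum of at most $2nD$ binary variables. Use binary search on the objective, and then fix variables one at a time. This reduces (1) to polynomially many (in $D$ and the input length) instances of the following question:

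$$\text{Is there }x\in\{0,1\}^n\text{ with }\textstyle\sum_ix_ia_i=b\text{ and }c\cdot x\le\gamma\,?\tag{2}$$

Each $a_i$ is a column of $A$, with repetitions allowed. From now on $n$ is the number of binary variables, and we call the indices *items*.

**Lattices.** For a finite family $(v_i)_{i\in I}$ of rational vectors, let $L$ be the lattice it generates, $V$ its real span, $k=\dim V$, and $L^*\subset V$ the dual lattice. Set $\det\{0\}=1$. For a real vector $p$ indexed by a subset of $I$, put $v(p)=\sum_ip_iv_i$.

Part (b) of the next lemma is the triangular enumeration of [7].

**Lemma 3.** *Suppose $\|v_i\|\le1$ for all $i$.*

*(a) If a subfamily generates $L'$, then $\det L\le\det L'\le1$. If $L'\ne L$ and the ranks agree, then $\det L'\ge2\det L$.*

*(b) A ball of radius $s\ge1$ contains at most $(3s)^k/\det L$ points of $L$. They can be listed within this time bound, up to a polynomial factor.*

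*(c) In polynomial time one can compute a rectangular box $\Pi\subset V$ whose $L^*$-translates tile $V$. It is centered at 0, has sides at least 1, and has volume $1/\det L$. Every $\theta\in\Pi$ satisfies $\operatorname{dist}(\theta,L^*)\ge\min(\|\theta\|,1/2)$.*

*Proof.* (a) Add generators one at a time. A generator in the current span divides the determinant by an integer, namely the index. Any other generator multiplies it by its distance from the span, which is at most 1.

(b) Choose $k$ independent generators. The Hermite normal form gives a basis of $L$ whose initial segments span the same subspaces as theirs. Its Gram–Schmidt lengths $\beta_l$ are at most 1 and have product $\det L$. Choose the coefficients of a lattice point from last to first. At step $l$ there are at most $2s/\beta_l+1\le3s/\beta_l$ choices.

(c) The reversed dual basis has Gram–Schmidt lengths $1/\beta_l$. Let $\Pi$ be its centered Gram–Schmidt box. Each tile contains the ball of radius $1/2$ about its center, which gives the last claim. ∎

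## 3. An exact rounding theorem

Let $M\ge100$ be an integer. Call the family $(v_i)_{i\in I}$ **tame** if:

- the ambient dimension is less than $M$, $|I|\le2^M$, and $\|v_i\|\le1$ for all $i$;
- $L$ has at most $2^M$ points of norm at most $|I|+M^2$.

A tame family has at most $2^M$ distinct subset sums. Put

$$\delta=M^{-3},\qquad \Theta=\{\theta\in V:\operatorname{dist}(\theta,L^*)\ge\delta\}.$$

For $p\in[0,1]^I$, let $\hat p_i=\min(p_i,1-p_i)$. Call $p$ **wide** if

$$\sum_i\hat p_i\,\|\theta\cdot v_i\|_{\mathbb T}\ge M^6\qquad\text{for all }\theta\in\Theta.$$

**Theorem 4.** *Let the family be tame, let $p$ be wide, and let $c\in\mathbb R^I$. There is $\lambda\in V$ with the following property. For every $t\in L$ with $\|t-v(p)\|\le M^2$, some $z\in\{0,1\}^I$ satisfies*

$$v(z)=t,\qquad c\cdot z\le c\cdot p+\lambda\cdot(t-v(p)).$$

*Proof.* Put $y=\hat p$ and $\|f\|_y=\sum_iy_i|f_i|$. For $\varphi\in V$, write $\varphi v$ for the vector $(\varphi\cdot v_i)_{i\in I}$. By Lemma 3(c), every vector of norm $\delta$ in $V$ lies in $\Theta$. Wideness and scaling therefore give

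$$\|\varphi v\|_y\ge M^9\|\varphi\|\qquad(\varphi\in V).\tag{3}$$

Choose $\lambda\in V$ minimizing $\|c-\lambda v\|_y$, and put

$$\bar c=c-\lambda v,\qquad \eta=\|\bar c\|_y,\qquad F=\{\varphi v+\alpha\bar c:\varphi\in V,\ \alpha\in\mathbb R\}.$$

It suffices to find $z$ with $v(z)=t$ and $\bar c\cdot z\le\bar c\cdot p$.

**Step 1: two random reserves.** For $J\subseteq I$, let $S_J$ be the set of subset sums of $(v_i)_{i\in J}$. As in Erdős and Heilbronn [6], consider

$$\rho_J(g)=\frac{|(S_J+g)\setminus S_J|}{|S_J|}\qquad(g\in L).$$

This function is subadditive and takes values in $[0,1]$. Moreover, $\rho_J(v_i)\le\rho_{J\setminus\{i\}}(v_i)$. To see this for $i\in J$, put $S=S_{J\setminus\{i\}}$. Then $(S_J+v_i)\setminus S_J\subseteq(S+2v_i)\setminus(S+v_i)$ and $|S_J|\ge|S|$.

Let $J(q)$ contain each $i$ independently with probability $qy_i$, and put $G(q)=\mathbb E\log|S_{J(q)}|$. Since $\log(1+s)\ge s$ on $[0,1]$,

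$$G'(q)=\sum_iy_i\,\mathbb E\log\bigl(1+\rho_{J(q)\setminus\{i\}}(v_i)\bigr)\ge\mathbb E\sum_iy_i\,\rho_{J(q)}(v_i).$$

We have $0\le G\le M$, so some $q\in(0,M^{-2})$ has $G'(q)\le M^3$. Fix this $q$. Independently for each $i$, put $i$ in $J_1$ with probability $qy_i$, in $J_2$ with probability $qy_i$, and otherwise in neither. The sets $J_1,J_2$ are disjoint, and each is distributed as $J(q)$. Let $J=J_1\cup J_2$.

The support of $y$ contains $J$. Restricted to this support, $F$ is a space of dimension at most $M$ normed by $\|\cdot\|_y$. Take an Auerbach basis $(f^l)$, that is, a basis of unit vectors in which every $f$ has coefficients of absolute value at most $\|f\|_y$. Then $\sum_{i\in J}|f_i|\le Y\|f\|_y$ for all $f\in F$, where

$$Y=\sum_l\sum_{i\in J}|f_i^l|,\qquad \mathbb EY\le2qM\le2/M.$$

By Markov's inequality, the following hold together with probability at least $1-14/M>0$:

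$$\sum_iy_i\,\rho_{J_1}(v_i)\le M^4,\qquad \sum_iy_i\,\rho_{J_2}(v_i)\le M^4,\tag{4}$$

$$\sum_{i\in J}|f_i|\le\tfrac16\|f\|_y\qquad(f\in F).\tag{5}$$

Fix such an outcome.

**Step 2: each reserve is almost invariant under short shifts.** Let $S$ and $\rho$ belong to $J_1$ or to $J_2$. On the torus $V/L^*$, let $\nu$ be the probability measure with density $|S|^{-1}\bigl|\sum_{s\in S}e^{2\pi\mathrm i\,\theta\cdot s}\bigr|^2$ relative to normalized Haar measure. Orthogonality of characters gives

$$\rho(g)=\int\bigl(1-\cos(2\pi\,\theta\cdot g)\bigr)\,d\nu(\theta).$$

We use the Fourier series

$$\|s\|_{\mathbb T}=\frac2{\pi^2}\sum_{j\ge1\text{ odd}}\frac{1-\cos(2\pi js)}{j^2}.$$

Bound $\rho(jv_i)$ by $j\rho(v_i)$ for $j\le2^M$, and by 1 for larger $j$. This gives

$$\int\|\theta\cdot v_i\|_{\mathbb T}\,d\nu=\frac2{\pi^2}\sum_{j\ge1\text{ odd}}\frac{\rho(jv_i)}{j^2}\le M\rho(v_i)+2^{-M}.$$

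Multiply by $y_i$ and sum over $i$. Wideness and (4) yield $M^6\nu(\Theta)\le M^5+1$, so $\nu(\Theta)\le2/M$. Hence every $g\in L$ with $\|g\|\le M^2$ satisfies

$$\rho(g)\le2\pi^2\delta^2\|g\|^2+2\nu(\Theta)\le\frac{20}{M^2}+\frac4M<\frac15.\tag{6}$$

**Step 3: together, the reserves fill a ball.** Consider the sets of lattice points in the centered balls of radii $0,M,2M,\dots,M^2$. The last has at most $2^M$ elements, so two consecutive sets $U\subseteq U^+$ satisfy $|U^+|\le2|U|$.

Average (6) over $U^+$. For $l=1,2$, this gives $s_l\in S_{J_l}$ such that $s_l+u\notin S_{J_l}$ for at most $|U^+|/5$ vectors $u\in U^+$.

Let $g\in L$ with $\|g\|\le M$. For $u\in U$, both $u$ and $g-u$ lie in $U^+$. Since $2|U^+|/5<|U|$, some $u\in U$ satisfies both $s_1+u\in S_{J_1}$ and $s_2+g-u\in S_{J_2}$. Write $s_1+s_2=v(z^0)$ with $z^0\in\{0,1\}^J$. We have shown that

$$v(z^0)+g\in S_J\qquad\text{for all }g\in L\text{ with }\|g\|\le M.\tag{7}$$

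**Step 4: rounding.** Put $K=I\setminus J$ and

$$g_0=t-v(z^0)-v(p_K)=(t-v(p))+v(p_J-z^0).$$

We claim that some $e\in\mathbb R^K$ with $|e_i|\le y_i$ satisfies $v(e)=g_0$ and $\bar c_K\cdot e=-\eta/6$.

The attainable pairs $(v(e),\bar c_K\cdot e)$ form a compact convex set. Fix $(\varphi,\alpha)\in V\times\mathbb R$ and put $f=\varphi v+\alpha\bar c$. By (5), the support function of this set at $(\varphi,\alpha)$ is

$$\sum_{i\in K}y_i|f_i|\ge\tfrac56\|f\|_y.$$

The choice of $\lambda$ gives $|\alpha|\eta\le\|f\|_y$, and hence $\|\varphi v\|_y\le2\|f\|_y$. By (3) and (5),

$$\varphi\cdot g_0-\frac{\alpha\eta}6\le M^2\|\varphi\|+\frac{\|\varphi v\|_y}6+\frac{\|f\|_y}6\le\frac{\|\varphi v\|_y}3+\frac{\|f\|_y}6\le\frac56\|f\|_y.$$

The claim follows by the separation theorem.

Thus $p_K+e$ belongs to the polytope $\{x\in[0,1]^K:v(x)=t-v(z^0)\}$. Take a vertex of this polytope minimizing $\bar c_K\cdot x$. It has at most $k$ fractional coordinates. Round each of them in a direction that does not increase $\bar c_K\cdot x$, and call the result $z_K$.

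The lattice vector $t-v(z^0)-v(z_K)$ has norm at most $k<M$. By (7), $z_K$ extends to $z\in\{0,1\}^I$ with $v(z)=t$. Finally, (5) gives

$$\bar c\cdot z\le\bar c\cdot p-\frac\eta6+\sum_{i\in J}|\bar c_i|\le\bar c\cdot p.\qquad∎$$

## 4. One flat character for a whole polytope

Every point that is not wide has a character witnessing this. At the cost of a factor $M$, one character serves for an entire polytope.

**Lemma 5.** *Let the family be tame, and let $P\subseteq[0,1]^I$ be a nonempty polytope with no wide point. Then some $\theta\in\Theta$ satisfies*

$$\sum_i\hat p_i\,\|\theta\cdot v_i\|_{\mathbb T}\le M^7\qquad\text{for all }p\in P.$$

*Proof.* Let $C$ be the convex hull of the compact set $\{(\|\theta\cdot v_i\|_{\mathbb T})_{i\in I}:\theta\in\Theta\}$. On $P\times C$, the function $(p,\xi)\mapsto\sum_i\hat p_i\xi_i$ is continuous, concave in $p$, and linear in $\xi$. By the minimax theorem, some $\xi\in C$ satisfies $\sum_i\hat p_i\xi_i\le M^6$ for all $p\in P$. Write $\xi_i=\mathbb E\|\theta\cdot v_i\|_{\mathbb T}$ for a finitely supported random $\theta\in\Theta$.

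Scan the items in order of increasing $\xi_i$. Add an item to a set $Z$, initially empty, whenever all subsets of the enlarged set have distinct sums. Tameness gives $|Z|\le M$. By construction, every $v_i$ is a $\{0,\pm1\}$-combination of vectors $v_j$ with $j\in Z$ and $\xi_j\le\xi_i$.

Taking expectations shows that some $\theta$ in the support satisfies

$$\sum_{j\in Z,\ \xi_j>0}\frac{\|\theta\cdot v_j\|_{\mathbb T}}{\xi_j}\le M.$$

This $\theta$ also has $\|\theta\cdot v_j\|_{\mathbb T}=0$ whenever $\xi_j=0$. The triangle inequality now gives $\|\theta\cdot v_i\|_{\mathbb T}\le M\xi_i$ for every $i\in I$. ∎

**Lemma 6.** *Suppose we are given a tame family and a nonempty polytope $P\subseteq[0,1]^I$, described by rational inequalities with auxiliary variables allowed. In time polynomial in the input length and $M^{k+1}/\det L$, we can do one of the following:*

*(a) correctly report that $P$ contains a wide point;*

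*(b) find integers $w_i$ and a vector $\theta$ with coordinates in $2^{-3M}\mathbb Z$, whose orthogonal projection $\theta_V$ to $V$ satisfies $\operatorname{dist}(\theta_V,L^*)\ge\delta/4$, such that*

$$\sum_i\hat p_i\,|\theta\cdot v_i-w_i|\le4M^7\qquad\text{for all }p\in P.\tag{8}$$

*Proof.* Cut the box $\Pi$ of Lemma 3 into at most $(2M^4)^k/\det L$ rectangular cells with sides at most $M^{-4}$. Each has diameter at most $\delta/10$. Discard the cells whose centers have norm less than $3\delta/4$, since they contain no point of $\Theta$. Every point of a remaining cell is at distance at least $\delta/2$ from $L^*$.

For a remaining cell with center $\theta_0$, let $w_i$ be an integer nearest to $\theta_0\cdot v_i$. Throughout the cell $|\theta\cdot v_i-w_i|\le3/4$, and therefore $|\theta\cdot v_i-w_i|\le3\|\theta\cdot v_i\|_{\mathbb T}$. Compute

$$\min_{\theta\in\text{cell}}\ \max_{p\in P}\ \sum_i\hat p_i\,|\theta\cdot v_i-w_i|.$$

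This is a linear program. Introduce variables $\xi_i\ge\pm(\theta\cdot v_i-w_i)$, and replace the inner problem $\max\{\xi\cdot y:p\in P,\ 0\le y\le p,\ y\le\mathbf 1-p\}$ by its dual.

If no cell has value at most $3M^7$, Lemma 5 justifies answer (a). Otherwise, take a minimizer from such a cell and round its coordinates to multiples of $2^{-3M}$. This moves it by at most $2^{-2M}\le\delta/4$ and changes each sum by at most 1, giving (b). ∎

## 5. The algorithm

We now decide (2). For an absolute constant $M_0\ge100$, set

$$M=\max\{M_0,\lceil m+\log(nD)\rceil^3\},\qquad H=M^{15},\qquad\Gamma=M^{16},$$

$$\kappa=\Gamma^{-2\lceil\log M\rceil},\qquad W=(M/\kappa)^mD.$$

Then $\log W=O(m\log^2M+\log D)=O(M^{1/3}\log^2M)$. We can therefore choose $M_0$ so that always

$$3\log W\cdot\log(3n+3M^2)\le M.\tag{9}$$

Put $v_i^0=(\kappa/M)B^{-1}a_i$ and $b^0=(\kappa/M)B^{-1}b$.

The algorithm explores a tree and answers yes if some node accepts. A **node** consists of:

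- a set $I\subseteq[n]$ of *active* items, with vectors $(v_i)_{i\in I}$ whose first $m$ coordinates are $v_i^0$;
- a weight $h_i\ge0$ and a prediction $r_i\in\{0,1\}$ for every $i\in[n]$;
- an estimate $\tau$ of $v(x_I)$, where $x$ is the unknown solution;
- a positive definite quadratic form $Q$ on the ambient space.

The symbols $L,V,k$ refer to the active family. At the root,

$$I=[n],\qquad v_i=v_i^0,\qquad h=r=0,\qquad\tau=b^0,\qquad Q=(M/\kappa)^2\|\cdot\|^2.$$

A node is processed in five steps.

**1. Relax.** For each $t\in L$ with $\|t-\tau\|\le4M$, let $t^0$ denote its first $m$ coordinates. Compute the minimum cost $\chi(t)$ of a binary assignment $z$ to the inactive items that differs from $r$ in at most $H/\kappa$ places and satisfies

$$t^0+\sum_{i\notin I}z_iv_i^0=b^0.$$

Let $T$ be the set of those $t$ for which such an assignment exists. Let $P$ consist of all $p\in[0,1]^I$ for which some probability vector $(\pi_t)_{t\in T}$ satisfies

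$$v(p)=\sum_t\pi_t\,t,\qquad c_I\cdot p+\sum_t\pi_t\,\chi(t)\le\gamma.$$

If $P$ is empty, stop at this node without accepting.

**2. Find a character.** Apply Lemma 6 to $P$. In case (a), accept. In case (b), put $\phi_i=M^5(\theta\cdot v_i-w_i)$ for $i\in I$.

**3. Update the predictions.** Take any $p^0\in P$, and let $r'\in\{0,1\}^I$ be a nearest binary vector. For each active $i$ with $M|\phi_i|>h_i$, replace $(h_i,r_i)$ by $(M|\phi_i|,r_i')$.

**4. Choose a cutoff.** Let $d(s)$ be the number of eigenvalues of $Q|_V$, relative to the Euclidean norm, that are at most $s^2$. Choose $R=\Gamma^{2l}$, with $l\in\{0,\dots,\lceil\log M\rceil\}$, such that

$$d(\Gamma R)\le2\,d(R/\Gamma).\tag{10}$$

Such an $l$ exists when $k<M$. Otherwise, induction would give $d(\Gamma^{2l+1})\ge2^l$ for all these $l$, forcing $k\ge M$. Note that $\kappa\le1/R\le1$. Put

$$E=\{i\in I:h_i>1/R\},\qquad I'=I\setminus E,\qquad Q'=Q+R^2\|\cdot\|^2,$$

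and let $L'$ be the lattice generated by $(v_i)_{i\in I'}$.

**5. Branch.** Greedily choose a maximal subset $\mathcal N$, with pairwise distances greater than 3, of

$$\mathcal E=\{e\in L:\|e\|\le H,\ Q(e)\le(\Gamma R)^2\}.$$

All children have active set $I'$ and the updated $h$ and $r$. For each $e'\in\mathcal N$, put $\tau'=\tau-v(r_E)-e'$ and do the following.

- If $L'\ne L$, create one child with vectors $v_i$, estimate $\tau'$ and form $Q'$.
- If $L'=L$, perform a **lift**. For each integer $s$ with $|s|\le M^{13}$, create a child with vectors $(v_i,\phi_i)$, estimate $\bigl(\tau',\ s+\sum_{i\in I'}r_i'\phi_i\bigr)$ and form $(g,\xi)\mapsto Q'(g)+\xi^2$.

## 6. Analysis

**Lemma 7.** *Consider a node at depth $j$. Suppose its path from the root contains $a$ lifts, and the other steps lower the rank by $\zeta$ in total. Then:*

*(i) Inactive items have $h_i>\kappa$. Active items have $\|v_i\|\le\max(h_i,\kappa)\le1$ and $Q(v_i)\le2j+1\le M^2$.*

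*(ii) $\det L\ge1/W$, $\ M^a\le W$, and $M^{k+\zeta}\le W^2$.*

*(iii) $j\le3\log W$, and the active family is tame.*

*Proof.* We use induction on the depth. By the inductive hypothesis and (9), $j\le3\log W+1<M$.

(i) An item becomes inactive only when $h_i>1/R\ge\kappa$, and its weight never changes afterwards. Active items have $h_i\le1$. The first $m$ coordinates of $v_i$ have norm at most $\kappa/M$. Each of the at most $M-1$ appended coordinates has absolute value at most $h_i/M$. Hence $\|v_i\|\le\max(h_i,\kappa)$.

At the root, $Q(v_i)\le1$. An item surviving Step 4 has $R^2\|v_i\|^2\le1$ and $\phi_i^2\le1$. So its $Q$-value increases by at most 2 per step.

(ii) The scaled columns of $A$ generate a full-rank sublattice of $(\kappa/M)B^{-1}\mathbb Z^m$. By Lemma 3(a), the root therefore has $\det L\ge1/W$. By the same lemma, a step other than a lift never decreases the determinant, and it either lowers the rank or at least doubles the determinant.

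In a lift, the new lattice $\tilde L$ projects onto $L$. It is contained in

$$\{(g,\ M^5(\theta\cdot g-z)):g\in L,\ z\in\mathbb Z\},$$

a lattice of rank $k+1$ and determinant $M^5\det L$. If $\tilde L$ has rank $k+1$, then $\det\tilde L\ge M^5\det L$.

Otherwise the projection $\tilde L\to L$ is an isomorphism. The integer $z$ is then an additive function of $g$, so $z=\theta^*\cdot g$ for some $\theta^*\in L^*$. Thus $\tilde L$ is the graph of $g\mapsto M^5(\theta_V-\theta^*)\cdot g$, and

$$\frac{\det\tilde L}{\det L}=\sqrt{1+M^{10}\|\theta_V-\theta^*\|^2}\ge\frac{M^5\delta}4\ge M.$$

So every lift multiplies the determinant by at least $M$. By (i) and Lemma 3(a), the determinant is at most 1. Hence $M^a\le W$. Finally, $k+\zeta\le m+a$ and $M^m\le W$ give $M^{k+\zeta}\le W^2$.

(iii) At most $\log W$ steps multiply the determinant by 2 or more. Every other step lowers the rank, so there are at most $\zeta\le2\log W$ of them. Thus $j\le3\log W$.

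The ambient dimension is $m+a\le2\log W<M$, and $n\le2^M$. By Lemma 3(b) and (9), the number of lattice points of norm at most $n+M^2$ is at most $(3n+3M^2)^{2\log W}\,W\le2^M$. ∎

In particular, Steps 2 and 4 are always well defined, and the tree is finite.

**Lemma 8.** *Some node accepts if and only if (2) has a solution.*

*Proof.* Suppose a node accepts. Then $P$ contains a wide point $p$, with an associated probability vector $\pi$. Every $t\in T$ satisfies $\|t-v(p)\|\le8M\le M^2$. Theorem 4 gives binary vectors $z^t$ with $v(z^t)=t$, using a single $\lambda$ for all $t$. When we average the cost bounds over $\pi$, the terms involving $\lambda$ cancel:

$$\sum_t\pi_t\bigl(c_I\cdot z^t+\chi(t)\bigr)\le c_I\cdot p+\sum_t\pi_t\,\chi(t)\le\gamma.$$

So for some $t$, the vector $z^t$ and the assignment attaining $\chi(t)$ together solve (2).

Conversely, let $x$ solve (2). Say that a node at depth $j$ *tracks* $x$ if

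$$\sum_{i\in[n]}h_i|x_i-r_i|\le jM^{14}\qquad\text{and}\qquad\|v(x_I)-\tau\|\le4j.\tag{11}$$

The root tracks $x$. Since the tree is finite, it suffices to show that a tracking node either accepts or has a tracking child.

At a tracking node, Lemma 7(i) shows that $x$ differs from $r$ on at most $H/\kappa$ inactive items. Hence $t=v(x_I)$ lies in $T$, and $\chi(t)\le\sum_{i\notin I}c_ix_i$. Therefore $x_I\in P$, and the node does not stop in Step 1.

Suppose it does not accept. The midpoint $p=(x_I+p^0)/2$ lies in $P$ and satisfies

$$\hat p_i=\tfrac12|x_i-p_i^0|\ge\tfrac14|x_i-r_i'|.$$

By (8),

$$\sum_{i\in I}|\phi_i|\,|x_i-r_i'|\le16M^{12}\le M^{13}.\tag{12}$$

So Step 3 increases the first sum in (11) by at most $M^{14}$, as required. In particular, the updated sum is at most $H$.

Put $e=v(x_E-r_E)$. Every $i\in E$ has $h_i>1/R\ge\kappa$, and hence $\|v_i\|\le h_i$. It follows that $\|e\|\le H$. The sum defining $e$ has at most $HR$ nonzero terms, each with $\sqrt{Q(v_i)}\le M$. So $\sqrt{Q(e)}\le HRM=\Gamma R$.

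Thus $e\in\mathcal E$, and some $e'\in\mathcal N$ has $\|e-e'\|\le3$. For this choice,

$$\|v(x_{I'})-\tau'\|=\|v(x_I)-\tau-(e-e')\|\le4j+3.$$

In a lift, (12) shows that one permitted integer $s$ estimates the new coordinate to within 1. So some child tracks $x$. ∎

Guessing $e$ in all $k$ dimensions at every step would bring back a quadratic exponent. The cutoff (10) avoids this: the number of directions we must guess is at most twice the number in which the ellipsoid of $Q$ shrinks substantially.

**Lemma 9.** *The tree has $W^{O(1)}$ nodes.*

*Proof.* At a branching node, put $d_-=d(R/\Gamma)$.

**The number of children.** Let $U\subseteq V$ be spanned by the eigenvectors of $Q|_V$ with eigenvalue at most $(\Gamma R)^2$. By (10), $\dim U\le2d_-$. For $e\in\mathcal E$, the condition $Q(e)\le(\Gamma R)^2$ implies that the component of $e$ orthogonal to $U$ has norm at most 1.

The projections to $U$ of the points of $\mathcal N$ therefore have pairwise distances greater than 1 and norms at most $H$. Comparing volumes gives

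$$|\mathcal N|\le(2H+1)^{2d_-}\le M^{32d_-}.$$

A lift multiplies the number of children by at most $M^{14}$.

**A second determinant.** Let $\Psi$ be the determinant of $L$ in the Euclidean structure $Q/M^2$. By Lemma 7(i), the generators have length at most 1 in this structure. Lemma 3(a) therefore applies and gives $\Psi\le1$. At the root, as in Lemma 7(ii), $\Psi\ge M^{-m}/D\ge1/W$.

Let $k'$ be the rank of $L'$. We follow $\Psi$ through one step in three stages.

- Passing from $L$ to $L'$, with $Q$ unchanged, does not decrease $\Psi$, by Lemma 3(a).
- The inequality $Q\le(R/\Gamma)^2\|\cdot\|^2$ holds on a $d_-$-dimensional subspace of $V$. That subspace meets the span of $L'$ in dimension at least $d_--(k-k')$. By the min–max principle, $Q$ has at least that many eigenvalues at most $(R/\Gamma)^2$ on the span of $L'$. Passing to $Q'$ adds $R^2$ to every eigenvalue, so it multiplies $\Psi$ by at least $\Gamma^{d_--(k-k')}$.
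- A lift that raises the rank multiplies $\Psi$ by at least $M^5/M$, by the computation in Lemma 7(ii). A lift that preserves the rank only increases the quadratic form on $L$, so it does not decrease $\Psi$.

Consequently, along any path from the root, $\Gamma^{\sum d_--\zeta}\le W$. With Lemma 7(ii), this gives $M^{\sum d_-}\le W^3$. The product of the numbers of children along the path is therefore at most

$$M^{32\sum d_-}\,M^{14a}\le W^{110}.$$

A walk that repeatedly chooses a uniformly random child reaches each leaf with probability at least $W^{-110}$. Hence there are at most $W^{110}$ leaves. The depth is at most $3\log W$, which completes the proof. ∎

**Proof of Theorem 1.** By Lemmas 8 and 9, it remains to bound the work at one node.

All lattice enumerations use radius at most $H$. By Lemmas 3(b) and 7(ii), they involve at most $(3H)^kW=W^{O(1)}$ points.

The values $\chi(t)$ are computed by dynamic programming over the inactive items. A state records the current item, the number of disagreements with $r$ so far, and the partial sum of the vectors $(z_i-r_i)v_i^0$. There are at most $H/\kappa=W^{O(1)}$ disagreements, and $\|v_i^0\|\le\kappa$. So every partial sum is a point of the root lattice of norm at most $H$, and there are $nW^{O(1)}$ states.

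The description of $P$ and the running time of Lemma 6 are polynomial in $W$ and the length of the node's data. The numbers $d(s)$ are computed exactly from the inertia of the rational form $Q-s^2\|\cdot\|^2$ on $V$.

The data also stay short. Each lift multiplies a common denominator of the $v_i$ and $\tau$ by at most $2^{3M}$. Each step changes $\tau$ by $O(n+H)$ in norm. In the ambient coordinates, $Q$ is diagonal with integer entries $W^{O(1)}$.

Thus (2) is decided in time $W^{O(1)}$ times a polynomial in its length, where $W=2^{O(m\log^2M)}D$. Put $\beta=\log(nD)$.

- If $\beta\le m^2$, then $m\log^2M=O(m\log^2m)$.
- If $\beta>m^2$, then $m\log^2M=O(\sqrt\beta\log^2\beta)=O(\beta)$.

In both cases, $W\le2^{O(m\log^2m)}(nD)^{O(1)}$. The reduction in Section 2 and the bound $D\le2^{O(m)}\Delta$ now give the theorem. ∎
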